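# The Space Complexity of Quantiles and Range Counting in Turnstile Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the memory needed for $\varepsilon$-approximate quantiles in a stream of insertions and deletions over a universe of size $U$. One rank, quantile or median query needs $\Theta(\min\{\varepsilon^{-1}\log^{3/2}U,\ \varepsilon^{-2}\log U\})$ words. Answering all quantile queries simultaneously needs $\Theta(\varepsilon^{-1}\log^{3/2}U\sqrt{\log(1/\varepsilon)})$ words when $\varepsilon\le1/\log U$, and we also give the tight bound for larger $\varepsilon$. In every fixed dimension $d$, one orthogonal range counting query needs $\Theta(\min\{\varepsilon^{-1}\log^{d+1/2}U,\ \varepsilon^{-2}\log U\})$ words. The lower bounds hold for arbitrary randomized algorithms.

## 1. Introduction

A *strict turnstile stream* inserts and deletes points of $[U]^d$, where $[U]=\{0,\dots,U-1\}$, and never deletes an absent point. Let $x$ be the final multiplicity vector, and put
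$$n=\|x\|_1,\qquad r_x(u)=\sum_{v\le u}x_v,\qquad L=\log_2U,$$
where $\le$ is coordinatewise.

- A *range query* asks for the number of points in an axis-parallel box, to within $\pm\varepsilon n$. A *rank query* is the special case $r_x(u)$.
- For $d=1$, a *quantile query* $q\in\{1,\dots,n\}$ asks for $w$ with $r_x(w)\ge q-\varepsilon n$ and $r_x(w-1)\le q+\varepsilon n$. The *median* is the case $q=\lceil n/2\rceil$.

A *single-query* algorithm answers each fixed query correctly with probability at least $2/3$. An *all-queries* algorithm answers all queries correctly at once with probability at least $2/3$. A word has $\Theta(L)$ bits.

### Previous results

Without deletions, $O(1/\varepsilon)$ words suffice for quantiles [GSW]. With deletions, the problem goes back to Gilbert, Kotidis, Muthukrishnan and Strauss [GKMS]. Cormode and Muthukrishnan [CM] used $O(\varepsilon^{-1}L^2\log(L/\varepsilon))$ words. The dyadic CountSketch [LWYC] uses $O(\varepsilon^{-1}L^{3/2}\log^{3/2}(L/\varepsilon))$ words.

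The best previous bounds are due to Bulánek, Kumar, Meka, Nelson and Sarlós [BKMNS]; see also the overview in [DV]. They give $O(\varepsilon^{-1}L^{3/2})$ words for one rank query, and $O(\varepsilon^{-1}L^{3/2}\log(1/\varepsilon))$ words for quantiles. Applied to the tensor power of the dyadic factorization, their theorem gives $O(\varepsilon^{-1}L^{3d/2})$ words for range counting. Random sampling [JW] gives $O(\varepsilon^{-2}L)$ words for all these problems.

The best lower bound was $\Omega(\varepsilon^{-1}L)$ words [BKMNS]. That paper also showed that no better matrix factorization improves $L^{3/2}$ by more than a $\log\log U$ factor. See [LMW] for a similar bound and [BH] for the sharp one. These factorization results constrain only one family of algorithms.

### New results

**Theorem 1.** Fix $d\ge1$ and $C\ge1$. There is $\varepsilon_0>0$ such that, for $U^{-0.99}\le\varepsilon\le\varepsilon_0$ and streams of length at most $U^C$, the optimal memory in words is as follows.

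**(a)** For a single rank or range query in $[U]^d$, and for a single quantile or median query when $d=1$, it is
$$\Theta\big(\min\{\varepsilon^{-1}L^{d+1/2},\ \varepsilon^{-2}L\}\big).$$

**(b)** For all rank queries or all quantile queries, with $d=1$, it is
$$\Theta\Big(\varepsilon^{-1}L^{3/2}\sqrt{\log\big(1+1/(\varepsilon^2L)\big)}\Big).$$

For $\varepsilon\le L^{-d}$, the comparison is:

| Problem | Previous lower | Previous upper | Tight bound |
|---|---|---|---|
| One rank, $d=1$ | $\varepsilon^{-1}L$ | $\varepsilon^{-1}L^{3/2}$ | $\varepsilon^{-1}L^{3/2}$ |
| One quantile | $\varepsilon^{-1}L$ | $\varepsilon^{-1}L^{3/2}\log(1/\varepsilon)$ | $\varepsilon^{-1}L^{3/2}$ |
| All quantiles | $\varepsilon^{-1}L$ | $\varepsilon^{-1}L^{3/2}\log(1/\varepsilon)$ | $\varepsilon^{-1}L^{3/2}\sqrt{\log(1/\varepsilon)}$ |
| One range query | $\varepsilon^{-1}L$ | $\varepsilon^{-1}L^{3d/2}$ | $\varepsilon^{-1}L^{d+1/2}$ |

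Algorithms may use a read-only random string free of charge. Our upper bounds need this only where they invoke the sampler of [JW], which happens only when $1/\varepsilon\le L^d$. That sampler can be derandomized at the cost of a factor $O((\log\log U)^2)$.

The range counting upper bound comes from a general result for the $M$-point query problem of [BKMNS].

**Theorem 2.** Let $M=AB$ have $V\ge2$ columns. Let $\alpha$ be the largest Euclidean norm of a row of $A$, and $\beta$ the largest Euclidean norm of a column of $B$. There is a linear sketch with
$$O\big(\varepsilon^{-1}\alpha\beta\sqrt{\log V\,\log(2/\delta)}+\log(V/\delta)\big)$$
counters with the following guarantee. For each $x\in\mathbb Z^V$ with $\|x\|_1\le V^{O(1)}$ and each row $u$, it returns $(Mx)_u\pm\varepsilon\|x\|_1$ with probability at least $1-\delta$. Each counter is $\langle s,Bx\rangle$ for a 4-wise independent sign vector $s$.

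The infimum of $\alpha\beta$ is the classical norm $\gamma_2(M)$. The bound in [BKMNS] instead depends on the $\ell_1$ norms of the columns of $B$.

### Ideas and credit

The lower bound recovers points whose weight is much *smaller* than the permitted error. Alice hides a secret point $v$ in a large public pool. Bob deletes the pool except for some random *decoys*. The algorithm cannot tell $v$ from a decoy, and it cannot ignore all the decoys. After averaging over the decoys, Bob therefore sees approximately the step $u\mapsto\mathbf 1[v\le u]$ plus bounded noise independent of $v$. Such noise cannot hide a step at most dyadic scales.

This decoy reduction is the main new ingredient. Geometric weights are a standard device [DIPW, BKMNS], and hiding points in a set that Bob deletes appears in [KNPWWY].

To locate the step we use the four-child probes that Harrison and Leeman [HL] introduced for private continual counting. For part (b) we interpolate, using a soft maximum, between their mean probes and the max/min telescoping of Bairaktari, Dahl and Larsen [BDL]. The upper bounds learn a coarse approximation and then estimate the residual, in the spirit of skimmed sketches [GGR] and Hutch++ [MMMW].

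## 2. The decoy reduction

Put $\eta=10^{-5}16^{-d}$. By taking $\varepsilon_0$ small, we may assume that $1/\varepsilon$ and $U$ exceed any given constant.

### 2.1 Threshold queries

A *threshold query* $(u,q)$, with $q$ an integer, must be answered $1$ if $r_x(u)>q+\varepsilon n$ and $0$ if $r_x(u)<q-\varepsilon n$. The querier knows $n$. The cases $q\le0$ and $q>n$ are trivial. Every problem in Theorem 1 answers the remaining cases:

- From a rank estimate $\hat r$, answer $\mathbf 1[\hat r\ge q]$.
- From an answer $w$ to quantile query $q$, answer $\mathbf 1[w\le u]$.
- For a median algorithm, reserve the two extreme elements of the universe. Insert $2q-n$ copies of the largest if $2q\ge n$, and $n-2q$ copies of the smallest otherwise. The median now answers quantile query $q$ with error at most $2\varepsilon n$.

Taking the majority of constantly many copies reduces the failure probability to $\eta$, for either type of guarantee. So fix a threshold algorithm with $S$ bits of memory, random string $\omega$, and failure probability at most $\eta$.

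### 2.2 The hard input

Set
$$h=J=\lfloor L/(1000d)\rfloor,\qquad G=[8^h]^d,\qquad \Lambda=\{h+2,h+4,\dots,3h\}.$$
Thus $|\Lambda|=h$. Sections 3 and 4 choose an integer $\sigma\in[1,h^d]$ and a number $\gamma\le\eta$ with $1/\gamma$ an integer. Put
$$N=\lfloor\sigma/(3\varepsilon)\rfloor,\qquad K=\gamma^{-2},\qquad m=32\sigma^2K.$$
The choices will satisfy
$$\varepsilon\sigma\le\eta\gamma^4/200,\qquad m^3\le4^{h-1}.\tag{1}$$
In particular $N\ge\sigma/(6\varepsilon)\ge Km/\eta$.

Place $N$ copies of $G$ along the diagonal of $[U]^d$. *Block* $b\in[N]$ is $G+b8^h(1,\dots,1)$. For each $j\in[J]$ and $b\in[N]$, choose independently:

- a *pool* $P_{j,b}\in\mathbb Z^G$, with independent entries uniform in $\{K,\dots,K+1/\eta-1\}$;
- a uniformly random *secret* $v_{j,b}\in G$.

Let $a_{j,b}=P_{j,b}+e_{v_{j,b}}$, placed in block $b$, where $e_v$ denotes a unit vector. Alice inserts the multiset $X=\sum_{j,b}2^ja_{j,b}$ in sorted order and sends the memory state $\Pi$ to Bob.

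Entries of $a_{j,b}$ are at most $m\le2^h$. Hence $\|X\|_1\le N2^{J+4dh}\le h^dU^{0.995}=o(U)$, and likewise $N8^h=o(U)$. So the blocks fit, and every stream below has length at most $U$.

Let bit $\ell$ of an integer be the bit of value $2^{\ell-1}$. The *hidden bits* are the bits in positions $\Lambda$ of the first coordinates of the secrets. Everything else is public: $\omega$, the pools, and all other bits of the secrets.

Order the $NJh$ hidden bits by decreasing $j$, then by $b$, then by decreasing $\ell$. Bob will predict each hidden bit from $\Pi$, the public data, and the earlier hidden bits.

### 2.3 What Bob computes

Fix $(j,b)$ and write $v,P,a$ for its secret, pool and their sum. Identify block $b$ with $G$. Define the *environment* $\mathcal E$ to consist of $\omega$, all the vectors $a_{j',b'}$ including $a$, and all the secrets except $v$.

For an integer vector $z$ with $0\le z\le a$, put
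$$x(z)=y+2^jz,\qquad y=\sum_{j'\le j,\ (j',b')\ne(j,b)}2^{j'}e_{v_{j',b'}}.$$
Consider the stream that inserts $X$ in sorted order and then deletes $X-x(z)$ in sorted order. Let $\mathrm{Ans}(z;u,q)\in\{0,1\}$ be the algorithm's answer to $(u,q)$ on this stream. For other $z$, set $\mathrm{Ans}=0$.

**The function $\mathrm{Ans}$ is determined by $\mathcal E$.** It does not depend on which point of $a$ is the secret.

Bob knows all pools and all secrets with $j'>j$. For any $\xi\in\{0,\dots,K\}^G$, he therefore knows the multiset $X-x(\xi+e_v)$, because $a-(\xi+e_v)=P-\xi\ge0$. He also knows $\|x(\xi+e_v)\|_1$. So he can evaluate $\mathrm{Ans}(\xi+e_v;u,q)$ by restarting the algorithm from $\Pi$.

We now define the decoys $\xi$. Let $I_\ell(s)$ be the dyadic interval of length $2^\ell$ containing $s$. For $w,u\in G$ put
$$\mu(w,u)=\prod_{i=1}^d\Big(\frac1h\sum_{\ell\in\Lambda}2^{-\ell}\,\mathbf 1[I_\ell(w_i)=I_\ell(u_i)]\Big).$$
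This matrix is symmetric, its rows sum to $1$, and its entries lie in $(0,2^{-h}]$.

A *cloud around $u$* is a vector in $\{0,1\}^G$ whose coordinates are independent with means $p_w=m\mu(w,u)$. By (1), $p_w<1$ and $\sum_wp_w^3\le m^34^{-h}\le1/4$.

Let $\nu_u$ be the law of a sum of $K$ independent clouds. The first is around $u$, and the others are around independent uniform points of $G$. By Markov's inequality,
$$\Pr_{\xi\sim\nu_u}[\|\xi\|_1>N]\le Km/N\le\eta.\tag{2}$$

Let $R=b(2^{j+1}-1)$, which is the mass of $y$ in the earlier blocks. For every $u\in G$, Bob computes
$$F(u)=\mathbb E_{\xi\sim\nu_u}\sum_{i=-\sigma}^{\sigma+1}\mathrm{Ans}\big(\xi+e_v;\ u,\ R+2^j(r_\xi(u)+i)\big)\ \in[0,4\sigma].\tag{3}$$

We analyze $F$ in an *ideal experiment*. There, $a$ is drawn from the pool distribution independently of $v$, all other variables are drawn as before, and $F$ is defined by (3).

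In the ideal experiment, $v$ is uniform and independent of $\mathcal E$. For each fixed $v$, the laws of $P+e_v$ and $P$ are at total variation distance $\eta$. So the real and ideal laws of $(\mathcal E,v)$ are within distance $\eta$.

### 2.4 A step plus independent noise

**Lemma 3.** Let $\xi$ have independent Bernoulli coordinates with means $p_w\in(0,1)$, where $\sum_wp_w^3\le1/4$. For every $g:\mathbb Z^G\to[0,B]$,
$$\sum_wp_w\big(\mathbb Eg(\xi+e_w)-\mathbb Eg(\xi)\big)^2\le B^2.$$

*Proof.* Put $\delta_w=\mathbb E[g(\xi)\mid\xi_w=1]-\mathbb Eg(\xi)$, so that $\mathrm{Cov}(g(\xi),\xi_w)=p_w\delta_w$. The variables $(\xi_w-p_w)/\sqrt{p_w(1-p_w)}$ are orthonormal. Bessel's inequality gives $\sum_wp_w\delta_w^2\le\mathrm{Var}\,g(\xi)\le B^2/4$.

With probability $1-p_w$, the vector $\xi+e_w$ equals $\xi$ with coordinate $w$ reset to $1$. Hence $|\mathbb Eg(\xi+e_w)-\mathbb E[g(\xi)\mid\xi_w=1]|\le Bp_w$. Since $\sum_wp_w(Bp_w)^2\le B^2/4$, the triangle inequality in $\ell_2(p)$ finishes the proof. ∎

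Write $\chi_v(u)=\mathbf 1[v\le u]$.

**Proposition 4.** In the ideal experiment there are functions $H:G\to[0,4\sigma]$ and $\rho,\phi\ge0$, all determined by $\mathcal E$, such that for all $u$,
$$|F(u)-\chi_v(u)-H(u)|\le\rho(v,u)+2\phi(u),\qquad\sum_w\mu(w,u)\rho(w,u)\le\gamma.$$
Moreover:

1. For a single-query algorithm, $\mathbb E\phi(u)\le3\eta$ for every $u$.
2. For an all-queries algorithm, $\phi(u)\le\phi_0+\phi_1(u)$. Here $\phi_0,\phi_1\ge0$ are determined by $\mathcal E$, we have $\mathbb E\phi_0\le2\eta$, and the average of $\phi_1$ over $G$ is at most $\gamma$.

*Proof.* For $c\in\{0,1\}$ define
$$g_u^c(z)=\sum_{i=-\sigma}^{\sigma+1}\mathrm{Ans}\big(z;\ u,\ R+2^j(r_z(u)-c+i)\big)\in[0,4\sigma].$$
Since $r_{\xi+e_v}(u)=r_\xi(u)+\chi_v(u)$, we have $F(u)=\mathbb E_\xi\, g_u^{\chi_v(u)}(\xi+e_v)$. With $\xi\sim\nu_u$, put
$$H(u)=\mathbb E_\xi\, g_u^0(\xi),\qquad\phi(u)=\Pr_\xi[g_u^1(\xi)-g_u^0(\xi)\ne1],$$
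$$\rho(w,u)=\max_{c}\big|\mathbb E_\xi\, g_u^c(\xi+e_w)-\mathbb E_\xi\, g_u^c(\xi)\big|.$$
The sums telescope:
$$g_u^1(z)-g_u^0(z)=\mathrm{Ans}(z;u,q^-)-\mathrm{Ans}(z;u,q^+),\qquad q^\pm=R+2^j\big(r_z(u)\pm(\sigma+1)\big).\tag{4}$$
This difference lies in $\{-1,0,1\}$, so $|\mathbb E_\xi\, g^1_u(\xi)-H(u)-1|\le2\phi(u)$. The first inequality follows.

Apply Lemma 3 to the first cloud, after averaging $g_u^c$ over the other clouds, and sum over $c$. This gives
$$\sum_w\mu(w,u)\rho(w,u)^2\le2(4\sigma)^2/m=\gamma^2.$$
Cauchy–Schwarz gives the second inequality.

Next suppose $\|z\|_1\le N$. Then $\varepsilon\|x(z)\|_1\le3\varepsilon N2^j\le\sigma2^j$. The lighter secrets in block $b$ have total weight $2^j-1$, so
$$0\le r_{x(z)}(u)-R-2^jr_z(u)<2^j.$$
The correct answers in (4) are therefore $1$ and $0$.

Every $\xi$ in the support of $\nu_u$ satisfies $\xi\le a$, so it defines a legal stream, and that stream is independent of $\omega$. Claim 1 follows from (2) and a union bound over the two queries.

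For claim 2, let $\mathrm{bad}(\xi)$ indicate that $\|\xi\|_1>N$ or that some query is answered wrongly on the stream for $\xi$. Fix $\mathcal E$ and put $\psi(u)=\mathbb E_{\xi\sim\nu_u}\mathrm{bad}(\xi)\ge\phi(u)$. Let $\phi_0$ be the average of $\psi$ over $G$, and let $\phi_1=|\psi-\phi_0|$. By (2) and the all-queries guarantee, $\mathbb E\phi_0\le2\eta$.

Now take all $K$ centers $u_1,\dots,u_K$ independent and uniform. By symmetry, $\mathbb E[\mathrm{bad}\mid u_i]=\psi(u_i)$ for every $i$. The variables $\psi(u_i)-\phi_0$ are projections of $\mathrm{bad}-\phi_0$ onto mutually orthogonal subspaces. Hence $K\,\mathbb E_u\phi_1(u)^2\le1$, and $\mathbb E_u\phi_1(u)\le\gamma$. ∎

### 2.5 From prediction to memory

For $\ell\in\Lambda$, number the quarters of $I_\ell(s)$ as $0,1,2,3$ from left to right. Let $I_\ell^-(s)<I_\ell^+(s)$ be the two quarters whose parity differs from that of the quarter containing $s$. They depend only on $I_\ell(s)$ and bit $\ell-1$ of $s$.

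Let $\theta_\ell(s)$ be the XOR of bits $\ell$ and $\ell-1$ of $s$. It equals $1$ exactly when $s$ lies between $I^-_\ell(s)$ and $I^+_\ell(s)$. Thus the one-dimensional step $\chi_s$ is constant on each of these two quarters, and
$$\chi_s|_{I^+_\ell(s)}-\chi_s|_{I^-_\ell(s)}=\theta_\ell(s).\tag{5}$$

A *decoder* guesses $\theta_\ell(v_1)$ from $F$, $\ell$, $I_\ell^\pm(v_1)$ and $v_2,\dots,v_d$, where $v_i$ is the $i$th coordinate of $v$.

**Lemma 5.** Suppose that for every $(j,b)$ a decoder errs with probability at most $1/4$ in the ideal experiment, with $\ell$ uniform in $\Lambda$. Then $S=\Omega(\sigma hJ/\varepsilon)$ bits, which is $\Omega(\sigma L/\varepsilon)$ words.

*Proof.* Bob can compute the decoder's input from $\Pi$, the public data and the earlier hidden bits. Bit $\ell-1$ is public, so guessing $\theta_\ell(v_1)$ is the same as guessing hidden bit $\ell$. His average error in the real experiment is at most $1/4+\eta\le1/3$.

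Given the public data, the hidden bits are independent and uniform. Let $\mathsf h$ be the binary entropy function. The chain rule, Fano's inequality and concavity of $\mathsf h$ give
$$S\ge I(\text{hidden bits};\Pi\mid\text{public data})\ge NJh\,(1-\mathsf h(1/3)).\qquad∎$$

## 3. The lower bound in Theorem 1(a)

Take
$$\gamma=\eta,\qquad\sigma=\big\lfloor(\eta^5/200)\min\{h^{d-1/2},1/\varepsilon\}\big\rfloor.$$
The first condition in (1) is immediate. The second holds because $m$ is polynomial in $h$.

In this section $\|\cdot\|$ is the $L^2$ norm for the uniform probability measure. For $f:[8^h]\to\mathbb R$ define
$$(D_\ell f)(s)=\operatorname*{avg}_{I_\ell^+(s)}f-\operatorname*{avg}_{I_\ell^-(s)}f,\qquad Wf=\frac1h\sum_{\ell\in\Lambda}(2\theta_\ell-1)D_\ell f.$$

Consider a dyadic interval of length $2^\ell$ on which $f$ has quarter averages $f_0,\dots,f_3$ and average $\bar f$. The average of $(D_\ell f)^2$ on this interval is
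$$\tfrac12\big[(f_2-f_0)^2+(f_3-f_1)^2\big]\le4\cdot\tfrac14\sum_i(f_i-\bar f)^2.$$
By the law of total variance, $\sum_\ell\|D_\ell f\|^2\le4\|f\|^2$.

The function $(2\theta_\ell-1)D_\ell f$ has mean zero on each such interval and is constant on its quarters. These functions are therefore orthogonal for different $\ell\in\Lambda$, which gives $\|Wf\|\le(2/h)\|f\|$.

Let $T_\ell=D_\ell\otimes W^{\otimes(d-1)}$, acting on functions on $G$. We need three properties.

*Signal.* By (5),
$$(T_\ell\chi_v)(v)=\theta_\ell(v_1)\prod_{i\ge2}\bar\theta(v_i),\qquad\bar\theta=\frac1h\sum_{\ell'\in\Lambda}\theta_{\ell'}.$$
Each $\bar\theta(v_i)$ is an average of $h$ independent fair bits. By Chebyshev's inequality, the product is at least $4^{-(d-1)}$ except with probability $4d/h$.

*Noise.* Since $v$ is uniform and independent of $H$,
$$\mathbb E_{\ell,v}(T_\ell H)(v)^2\le\frac4h\Big(\frac2h\Big)^{2(d-1)}(4\sigma)^2\le4^d\eta^2.$$

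*Perturbation.* The matrix entries satisfy $|D_\ell(s,t)|\le4\cdot2^{-\ell}\mathbf 1[t\in I_\ell(s)]$. Hence $\mathbb E_\ell|T_\ell(v,u)|\le4^d\mu(v,u)$. Since $\mu$ is doubly stochastic, Proposition 4 gives
$$\mathbb E\big|\big(T_\ell(F-\chi_v-H)\big)(v)\big|\le4^d(\gamma+6\eta)=7\cdot4^d\eta.$$

The decoder computes $(T_\ell F)(v)$, which depends on $v_1$ only through $I^\pm_\ell(v_1)$. It outputs $1$ if this value is at least $4^{-d}$, and $0$ otherwise.

The last two properties give $\mathbb E|(T_\ell(F-\chi_v))(v)|\le8\cdot4^d\eta$. By Markov's inequality, the decoder errs with probability at most
$$8\cdot16^d\eta+4d/h\le1/4.$$
Lemma 5 gives $\Omega(\sigma L/\varepsilon)=\Omega(\min\{\varepsilon^{-1}L^{d+1/2},\varepsilon^{-2}L\})$ words. ∎

## 4. The lower bound in Theorem 1(b)

Here $d=1$. If $\varepsilon^2L>1/10$, the claimed bound is $\Theta(\varepsilon^{-2}L)$ and follows from part (a). Otherwise put
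$$t=\min\{h,\ \ln(1/(\varepsilon\sqrt h))\}.$$
Then $t\ge1$. Since $h\le L$ and $h=\Omega(\log(1/\varepsilon))$, we also have $t=\Omega(\log(1+1/(\varepsilon^2L)))$. With $c=\eta^5/3200$, take
$$\sigma=\lfloor c\sqrt{ht}\rfloor,\qquad1/\gamma=\lceil e^{t/10}/\eta\rceil,\qquad\lambda=\sigma/(\eta h).$$

The conditions (1) hold because
$$\varepsilon\sigma\le c\sqrt t\,e^{-t}\le ce^{-t/2}\le\eta\gamma^4/200,\qquad m=O(h^2e^{h/5}).$$
Also $0<\lambda\le1$ and $5\lambda\sigma\le t/10$, so $\gamma e^{5\lambda\sigma}\le\eta$.

We replace averages by soft maxima:
$$\Phi_I(f)=\frac1\lambda\ln\operatorname*{avg}_{u\in I}e^{\lambda f(u)},\qquad\Delta(f)=\Phi_{I_\ell^+(v)}(f)-\Phi_{I_\ell^-(v)}(f).$$
The decoder outputs $\mathbf 1[\Delta(F)\ge1/2]$. Adding a constant to $f$ adds the same constant to $\Phi_I(f)$. So (5) gives
$$\Delta(H+\chi_v)=\theta_\ell(v)+\Delta(H).$$
The decoder is therefore correct whenever $|\Delta(H)|<1/4$ and $|\Delta(F)-\Delta(H+\chi_v)|<1/4$.

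*Noise.* For an interval $I$ with quarters $Q_0,\dots,Q_3$, put
$$\bar\Phi=\tfrac14\sum_i\Phi_{Q_i}(H),\qquad\mathrm{gap}(I)=\Phi_I(H)-\bar\Phi,\qquad y_i=\lambda(\Phi_{Q_i}(H)-\bar\Phi).$$
Since $\sum_iy_i=0$,
$$e^{\lambda\,\mathrm{gap}(I)}=\tfrac14\sum_ie^{y_i}=1+\tfrac14\sum_i(e^{y_i}-1-y_i).$$
Every summand on the right is nonnegative, so $\mathrm{gap}(I)\ge0$.

If two of the values $\Phi_{Q_i}(H)$ differ by at least $1/4$, then some $|y_i|\ge\lambda/8$. Its summand is at least $(\lambda/8)^2/3$. In that case
$$\mathrm{gap}(I)\ge\lambda^{-1}\ln(1+\lambda^2/768)\ge\lambda/800.$$

Since $v$ is uniform and independent of $H$, the gaps telescope:
$$\sum_{\ell\in\Lambda}\mathbb E_v\,\mathrm{gap}(I_\ell(v))=\Phi_G(H)-\mathbb E_v\Phi_{I_h(v)}(H)\le4\sigma.$$
Therefore $\Pr[|\Delta(H)|\ge1/4]\le3200\sigma/(\lambda h)=3200\eta$.

*Perturbation.* Both $F$ and $H+\chi_v$ take values in $[0,5\sigma]$. At each function on the segment between them, the gradient of $\Phi_I$ is a probability vector on $I$ with entries at most $e^{5\lambda\sigma}/|I|$. Proposition 4 thus gives
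$$|\Phi_I(F)-\Phi_I(H+\chi_v)|\le2\phi_0+e^{5\lambda\sigma}\operatorname*{avg}_{u\in I}\big(\rho(v,u)+2\phi_1(u)\big).$$
Sum this over $I=I^\pm_\ell(v)$ and use $\mathbb E_\ell|D_\ell(v,u)|\le4\mu(v,u)$. We obtain
$$\mathbb E|\Delta(F)-\Delta(H+\chi_v)|\le8\eta+12\gamma e^{5\lambda\sigma}\le20\eta.$$

The decoder errs with probability at most $3200\eta+80\eta<1/4$. Lemma 5 gives $\Omega(\sigma L/\varepsilon)=\Omega(\varepsilon^{-1}L^{3/2}\sqrt t)$ words. ∎

## 5. Upper bounds

We may assume $U$ is a power of two. In strict turnstile streams, one counter stores $n$. We use two known tools.

**Inner products** [AMS, AGMS]. Take $O(w\log(2/\delta))$ independent sign vectors $s$, each 4-wise independent. For fixed vectors $p,p'$, a median of means of the products $\langle s,p\rangle\langle s,p'\rangle$ equals
$$\langle p,p'\rangle\pm\|p\|_2\|p'\|_2/\sqrt w\tag{6}$$
with probability at least $1-\delta$.

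**Sampling** [JW, Theorem 3 and Corollary 2]. With a free random string, $O(L)$ words suffice for a sampler that fails with probability at most $1/2$. When it does not fail, it returns each $v$ with probability $x_v/n\pm U^{-c}$, for any desired constant $c$.

Hence, for $k\le U^{O(1)}$, $O(kL)$ words give $k$ independent samples from $x/n$, up to total variation error $0.01$. By Chebyshev's inequality, $O(\varepsilon^{-2})$ samples answer one range query. For $d=1$ they answer all rank and quantile queries, by the Dvoretzky–Kiefer–Wolfowitz inequality. This gives every $O(\varepsilon^{-2}L)$ bound in Theorem 1.

### 5.1 Proof of Theorem 2, and range counting

Put $g=\alpha\beta/\varepsilon$ and $\tau=\log(2/\delta)$, and let
$$k=\big\lceil g\sqrt{\tau/\log V}\big\rceil,\qquad w=12\big\lceil g\sqrt{(\log V)/\tau}\big\rceil.$$
Let $\mathcal N$ consist of the vectors $(2^i/k)(y_1+\dots+y_k)$, where $0\le i\le O(\log V)$ and each $y_l\in\{0,\pm e_1,\dots,\pm e_V\}$. Then $\log|\mathcal N|=O(k\log V)$.

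We claim that some $x'\in\mathcal N$ satisfies
$$\|B(x-x')\|_2^2\le4\beta^2\|x\|_1^2/k.$$
This is Maurey's empirical method. The case $x=0$ is trivial, so choose $2^i\in[\|x\|_1,2\|x\|_1)$. Independently, let each $y_l$ equal $\mathrm{sign}(x_v)e_v$ with probability $|x_v|/2^i$, and $0$ with the remaining probability. Then $\mathbb Ex'=x$ and $\mathbb E\|B(x-x')\|_2^2\le4^i\beta^2/k$, which proves the claim.

Keep two independent sketches of $Bx$. The first has $O(k\log V+\tau)$ counters. By linearity, (6) and a union bound, with probability $1-\delta/2$ it estimates $\|B(x-x')\|_2^2$ within a factor $1\pm\frac12$ for all $x'\in\mathcal N$. The vector $\hat x\in\mathcal N$ with the smallest estimate then satisfies
$$\|B(x-\hat x)\|_2^2\le12\beta^2\|x\|_1^2/k.$$

The second sketch has $O(w\tau)$ counters and is independent of $\hat x$. Output $(M\hat x)_u$ plus its estimate of $\langle A_u,B(x-\hat x)\rangle$. With probability $1-\delta/2$, the error is at most
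$$\alpha\beta\|x\|_1\sqrt{12/(kw)}\le\varepsilon\|x\|_1.$$
The total number of counters is $O(k\log V+w\tau)$, as claimed. ∎

The search over $\mathcal N$ takes exponential time but fits in the stated memory.

For rank queries, let $B$ list the masses of all dyadic boxes, and let row $u$ of $A$ indicate the dyadic decomposition of $\{v:v\le u\}$. Then $\alpha,\beta\le(L+1)^{d/2}$. Each counter and each sign seed takes $O(1)$ words. So one rank query with failure probability $\delta$ takes
$$O\big(\varepsilon^{-1}L^{d+1/2}\sqrt{\log(2/\delta)}+\log(1/\delta)\big)\ \text{words}.\tag{7}$$
A box count is a signed sum of $2^d$ ranks. This proves the rank and range upper bounds in Theorem 1(a).

### 5.2 One quantile

From now on $d=1$. Write $x(I)$ for the mass of an interval $I$. Here the coarse approximation can be found efficiently.

**Lemma 6.** Using $O(kL)$ words, one can compute numbers $\hat z_I$ for the proper dyadic intervals $I$, and a partition of $[U]$ into intervals, such that:

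- $\mathbb E\sum_I(x(I)-\hat z_I)^2\le2Ln^2/k$;
- the expected number of parts is at most $5kL$;
- each part is a singleton or has mass at most $n/k$.

*Proof.* At each depth of the dyadic tree, keep an independent Count-Min sketch [CM] with three rows of $8k$ buckets and pairwise independent hashing. It overestimates a fixed $x(I)$ by some $Y\ge0$ with $\Pr[Y>y]\le(n/(8ky))^3$. Hence $\mathbb EY^2\le3(n/(8k))^2$.

Visit both children of the root. *Expand* a visited non-leaf, meaning visit its children, if its estimate exceeds $n/k$. Let $\hat z_I$ be the estimate if $I$ is visited, and $0$ otherwise. The visited, unexpanded intervals form the partition.

The set visited at a given depth is independent of that depth's sketch. At most $2k$ intervals at that depth have mass above $n/(2k)$. Any other visited interval is expanded with probability at most $1/64$. So the expected numbers $c_i$ of visited intervals satisfy $c_{i+1}\le2(2k+c_i/64)$, and $c_i\le5k$ by induction.

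At each depth, visited intervals contribute at most $5k\cdot3(n/(8k))^2\le n^2/k$ to the expected squared error. Unvisited intervals have mass at most $n/k$ each, so they also contribute at most $n^2/k$. ∎

Take $k=\lceil8\sqrt L/\varepsilon\rceil$. At each depth, also keep two independent one-row CountSketches [CCF] with $k$ buckets. Condition on $\hat z$ and subtract it from these sketches by linearity.

For any fixed $I$ at depth $i$, we get two independent unbiased estimates $Z'_I$ and $Z''_I$ of $x(I)$. Each has variance at most
$$s_i=\frac1k\sum_{I'\text{ at depth }i}(x(I')-\hat z_{I'})^2.$$
By Lemma 6, $\mathbb E\sum_is_i\le(\varepsilon n)^2/32$.

To answer query $q$, walk down from the root. Maintain an estimate $\hat R$, initially $0$, of the mass to the left of the current interval. Let $I$ be the current left child. If $\hat R+Z'_I\ge q$, go left. Otherwise go right and add $Z''_I$ to $\hat R$. Output the final leaf.

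The decision at each depth does not use that depth's $Z''$, so the error of $\hat R$ is a martingale. By Kolmogorov's inequality, it stays within $\varepsilon n/2$ except with probability $1/8$. By Chebyshev's inequality and a union bound, all the values $Z'_I$ used are within $\varepsilon n/2$ of $x(I)$ except with probability $1/8$.

When both events hold, the current interval $[u,u']$ always satisfies $r_x(u')\ge q-\varepsilon n$ and $r_x(u-1)\le q+\varepsilon n$. So the output is correct. The memory is $O(\varepsilon^{-1}L^{3/2})$ words, which completes Theorem 1(a). ∎

### 5.3 All quantiles

It suffices to estimate all ranks, with $\hat r(U-1)=n$. The least $u$ with $\hat r(u)\ge q$ then answers quantile query $q$.

Sampling handles $\varepsilon^2L>1/10$. In the remaining cases we estimate ranks at a few *anchors*, chosen independently of the sketch that estimates them. We treat $-1$ as an anchor of rank $0$.

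**Case $\varepsilon\le1/L$.** Let $\tau=\log_2(1/\varepsilon)\le L$, and apply Lemma 6 with $k=\lceil2\sqrt{L\tau}/\varepsilon\rceil$. With probability at least $0.8$, there are at most $50kL=\varepsilon^{-O(1)}$ parts and the squared error is at most $20Ln^2/k$.

Use the right endpoints of the parts as anchors. The rank of any $u$ is within $n/k\le\varepsilon n/2$ of the rank of the last anchor at or before $u$.

Each prefix is a disjoint union of at most $L$ proper dyadic intervals. Apply (6) to the residual vector $(x(I)-\hat z_I)_I$, with $w=\lceil80L^2/(k\varepsilon^2)\rceil$ and $\delta=1/(500kL)$. With probability at least $0.9$, every anchor's rank is estimated to within $\varepsilon n/2$. The memory is
$$O(kL+w\tau)=O(\varepsilon^{-1}L^{3/2}\sqrt\tau).$$
This is the required bound, since $1/(\varepsilon^2L)\ge1/\varepsilon$.

**Case $1/L<\varepsilon\le(10L)^{-1/2}$.** For a large constant $C'$, draw $s=\lceil C'/(\varepsilon^2L)\rceil$ samples as anchors. Estimate their ranks to within $\varepsilon n/2$ using (7) with $\delta=1/(10s)$.

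Draw $k=\lceil\sqrt L/\varepsilon\rceil$ further samples. For a query $u$, let $u_0\le u$ be the last anchor. Add to the estimated rank of $u_0$ the quantity $n/k$ times the number of these further samples in $(u_0,u]$.

The anchors cut the rest of $[U]$ into gaps, of relative masses $p_i$. Generating samples by the inverse distribution function places these gaps inside distinct spacings of $s$ uniform points in $[0,1]$. Hence $\mathbb E\sum_ip_i^2\le2/s$.

Fix the anchors. Let $Y_i$ be the largest deviation of the sample count from its mean, over all prefixes of gap $i$. By symmetrization, $\mathbb EY_i^4$ is at most $16$ times the fourth moment of the maximum absolute value of a simple random walk with $\mathrm{Bin}(k,p_i)$ steps. Doob's inequality then gives $\mathbb EY_i^4=O(k^2p_i^2+kp_i)$. Averaging over the anchors,
$$\Pr\big[\max_iY_i>\varepsilon k/2\big]=O\Big(\frac{k^2/s+k}{(\varepsilon k)^4}\Big)=O\Big(\frac1{C'}+\frac1{\sqrt L}\Big)\le0.1.$$

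So all ranks are correct with probability at least $2/3$. Since $s=O(k)$, the memory is $O(\varepsilon^{-1}L^{3/2}\sqrt{\log s})$ words. This completes Theorem 1(b). ∎

## 6. What remains open

Theorem 1 does not give the optimal dependence on a vanishing failure probability, or the all-queries complexity for $d\ge2$. It also does not cover streams whose total length is $U^{o(1)}$.
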